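\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cR{\mathcal R}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cJ{\mathcal J}
\def\cS{\mathcal S}
\def\cK{\mathcal K}
\def\cF{\mathcal F}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\sT{\mathsf T}
\def\p{\partial}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title[Multi-solitary water waves]{Multi-solitary gravity water waves of large amplitude with general vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional gravity water waves of finite depth on a shear current, without surface tension. We prove that any finite collection of solitary waves with distinct speeds on a linearly stable current is the large-time limit of a smooth solution of the free-boundary Euler equations. The convergence is exponential in every Sobolev norm. The waves are required to be smooth and exponentially localized, to have no critical layers, and to satisfy the Taylor sign condition. They may have any amplitude, may travel in either direction, and are not assumed to be stable. The theorem covers every wave on the global curves with favorable vorticity of Chu, Wang and Zhang \cite{cwz}, and it appears to be new even for small irrotational waves. The proof reduces the linearized problem to a finite system of convolution equations in time, and then applies the Nash--Moser theorem.
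\end{abstract}
\maketitle

\section{Introduction}

More than a century separates Russell's observation of a solitary wave from the proof that the Euler equations admit one. For irrotational flow, Friedrichs and Hyers \cite{fh} obtained waves of small amplitude. Amick and Toland \cite{at} obtained a connected family that extends to the wave of greatest height, whose crest is the $120^\circ$ corner predicted by Stokes \cite{aft}.

The theory for waves on a sheared current came later. Small solitary waves with vorticity were constructed by Ter-Krikorov \cite{tk}, Hur \cite{hur} and Groves and Wahl\'en \cite{gw}, and large ones by Wheeler \cite{wheeler}. For constant vorticity, Haziot and Wheeler \cite{hw} found global curves of solutions in a formulation that permits overturning, and D\'avila, del Pino, Musso and Wheeler \cite{dpmw} produced waves that do overhang. Chu, Wang and Zhang \cite{cwz} extended the global curves to non-constant vorticity. Chu, Ding, Wang and Zhang \cite{cdwz} then showed that these curves approach an extreme wave when the vorticity is favorable. Each of these results describes a single wave travelling alone.

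Solitary waves owe their importance to a further property: several of them can be present at once, draw apart, and keep their shapes. For the Korteweg--de Vries equation this is expressed by the explicit $N$-soliton solutions. For non-integrable semilinear equations, solutions that converge to a sum of solitons were constructed by Merle \cite{merle} and Martel \cite{martel}, and for unstable solitons by C\^ote, Martel and Merle \cite{cmm}. For water waves, such behavior is seen in experiments and computations \cite{craig}, and it is justified for small waves over long but finite times \cite{sw}. The closest earlier result is due to Ming, Rousset and Tzvetkov \cite{mrt}, who constructed two-soliton solutions from small irrotational waves with strong surface tension. Their proof uses the fact that the Hessian of the Hamiltonian at such a wave is positive apart from finitely many directions. Without surface tension the Hessian has infinitely many directions of each sign. Pego and Sun \cite{ps} proved linear stability of small irrotational gravity waves by other means, whereas steep waves are expected to be unstable \cite{lin}. We know of no earlier construction of a multi-solitary solution for pure gravity waves.

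In this paper we construct such solutions for large amplitudes and general vorticity. Take $N$ solitary waves with profiles $\eta_j$ and distinct speeds $c_j$ on the same current of depth one. Assume that they have no critical layers and satisfy the Taylor sign condition, and that the current is linearly stable. Theorem \ref{main} gives a smooth solution, defined for all large $t$, such that
\[
\Big\|\eta(t,\cdot)-1-\sum_{j=1}^N\big(\eta_j(\cdot-c_jt)-1\big)\Big\|_{H^s}\le C_se^{-\delta t}\qquad\text{for every }s,
\]
with a similar estimate for the velocity. The stability hypothesis concerns only the flat current. It holds for every constant vorticity and for the favorable currents of \cite{cwz}, and it can be relaxed to a bound on the growth rate. The theorem does not cover overhanging waves, does not assert uniqueness, and does not follow the solution through a collision.

There are two obstacles. The first is that the waves change the linearized operator at top order, so they are not compact perturbations of the current. We use the fact that short disturbances move with the fluid and therefore pass through each wave. A bounded weight that increases in the direction of passage then absorbs the top-order terms. This adapts the ghost weight of Alinhac \cite{ghost}. The second obstacle is that the spectrum of a large wave is unknown. We show that a damping of finite rank, travelling with the waves, makes the linearized evolution grow as slowly as that of the current. Removing the damping leads to a finite system of Volterra equations, which is asymptotically of convolution type. Its determinant is holomorphic, so the system can be solved at all but countably many decay rates, wherever its zeros lie. We also use material layer coordinates of the kind introduced in \cite{zakharov}, Alinhac's good unknown \cite{alinhac}, and the Nash--Moser approach to water waves of Lannes \cite{lannes}.

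Section 2 states the equations and rewrites them on a fixed strip. Section 3 computes the linearization. Section 4 constructs the weighted energy and the damping, and Section 5 solves the linearized problem. Section 6 proves the main result and applies it to the waves of \cite{cwz}. The appendix contains the elliptic and commutator estimates.

We use the following notation. The strip $\cR=\R\times(0,1)$ has coordinates $(x,r)$, top $\Gamma$ and bottom $B$. We write $\|\cdot\|_s$ for the $H^s$ norm on $\R$, on $\cR$, or on a product of such spaces. Fourier multipliers $G(D)$ act in $x$, the dual variable is $k$, and $\la k\ra=(1+k^2)^{1/2}$. Given speeds $c_j$, we put $(\sT_jf)(t,x)=f(x-c_jt)$.

\section{Governing equations and reformulations}

\subsection{Governing equations}
The fluid occupies $\{0<Y<\eta(t,X)\}$, with velocity $(u,v)$, pressure $P$ and gravity $g>0$. It satisfies
\begin{equation}\label{euler}
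\begin{aligned}
u_X+v_Y=0,\quad (\p_t+u\p_X+v\p_Y)(u,v)&=-\nabla P-(0,g)&&\text{in the fluid},\\
\eta_t+u\eta_X=v,\quad P&=0&&\text{on }Y=\eta,\\
v&=0&&\text{on }Y=0.
\end{aligned}
\end{equation}
As $|X|\to\infty$ we require $\eta\to1$ and $(u,v)\to(U(Y),0)$. The current $U\in C^\infty([0,1])$ is given, and $\omega=U'$ is its vorticity.

\subsection{The laminar solution}
The normal modes of the current, with wave number $k\in\R\setminus\{0\}$ and phase speed $c\in\mathbb C\setminus\R$, are the nontrivial solutions of Rayleigh's problem
\begin{equation}\label{rayleigh}
\begin{gathered}
(U-c)(\varphi''-k^2\varphi)=U''\varphi\quad\text{on }(0,1),\qquad\varphi(0)=0,\\
(U(1)-c)^2\varphi'(1)=\big(g+U'(1)(U(1)-c)\big)\varphi(1).
\end{gathered}
\end{equation}
Let $\sigma_*$ be the supremum of $|k\operatorname{Im}c|$ over these modes, and let $\sigma_*=0$ if there are none. In the latter case the current is \emph{linearly stable}. The next criterion is of Rayleigh--Fj\o rtoft type; compare \cite{yih}.

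\begin{lemma}\label{stable}
If $U''(U-U(1))\ge0$ on $[0,1]$, then the current is linearly stable.
\end{lemma}
\begin{proof}
We may assume $U(1)=0$. Testing \eqref{rayleigh} with $\bar\varphi/(U-c)$ gives
\[
\int_0^1\Big(|\varphi'|^2+k^2|\varphi|^2+\frac{U''|\varphi|^2}{U-c}\Big)=\Big(\frac g{c^2}-\frac{U'(1)}c\Big)|\varphi(1)|^2.
\]
Multiply by $c$, take imaginary parts and divide by $\operatorname{Im}c$. This yields
\[
\int_0^1\Big(|\varphi'|^2+k^2|\varphi|^2+\frac{UU''|\varphi|^2}{|U-c|^2}\Big)+\frac{g|\varphi(1)|^2}{|c|^2}=0,
\]
so $\varphi=0$.
\end{proof}

\subsection{Equivalent system}
We look for flows made of material layers $Y=h(t,x,r)$, with $X=x$ and $0\le r\le1$, such that the layer $r$ carries the vorticity $\omega(r)$. The unknowns are the thickness $H=h_r>0$ and the quantity $\xi=u+\eta_xv$ on the surface. They determine $h=\int_0^rH$ and $\eta=h|_\Gamma$. We put
\[
q=(H-1,\ \xi-U(1))\in X^s:=H^s(\cR)\times H^s(\R).
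\]
In the variables $(x,r)$, the stream function $\psi=\psi[q]$ solves
\begin{equation}\label{stream}
\operatorname{div}(A\nabla\psi)=H\omega\ \text{ in }\cR,\qquad \psi=0\ \text{ on }B,\qquad \p_\nu\psi=\xi\ \text{ on }\Gamma,
\end{equation}
with $\psi-\psi_0\in H^1(\cR)$, where $\psi_0=\int_0^rU$ and
\[
A=\begin{pmatrix}H&-h_x\\-h_x&(1+h_x^2)/H\end{pmatrix},\qquad \p_\nu\psi=(0,1)\cdot A\nabla\psi.
\]
In physical variables, $\operatorname{div}(A\nabla\cdot)$ is $H$ times the Laplacian, and $\p_\nu=\p_Y-\eta_x\p_X$. The velocity is $u=\psi_r/H$, $v=h_xu-\psi_x$. The evolution is
\begin{equation}\label{system}
\p_tq+\cF(q)=0,\qquad \cF(q)=\Big(\psi_{xr},\ \p_x\big[g\eta+u\xi-\tfrac12(u^2+v^2)\big]_\Gamma\Big).
\end{equation}

\begin{lemma}\label{equiv}
Every smooth solution of \eqref{system} with $\inf H>0$ gives a solution of \eqref{euler}.
\end{lemma}
\begin{proof}
The velocity is divergence free, is tangent to the bed, and has vorticity $u_Y-v_X=\omega(r)$. Integrating the first equation in $r$ gives $h_t+\psi_x=0$, that is, $h_t+uh_x=v$. Thus the layers, including the surface, are material, and the vorticity is transported. Hence the momentum equation holds for some $P$. On $\Gamma$ let $D_t=\p_t+u\p_x$. From $D_t\eta=v$ and $\xi=u+\eta_xv$ we get
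\[
\xi_t+\p_x\big(u\xi-\tfrac12(u^2+v^2)\big)=D_tu+\eta_xD_tv=-\p_x(P|_\Gamma)-g\eta_x.
\]
So the second equation says that $P|_\Gamma$ depends only on $t$, and we normalize it to be zero.
\end{proof}

\subsection{Solitary waves and their sum}
\begin{definition}\label{regular}
A \emph{regular solitary wave} with speed $c$ and decay rate $\kappa>0$ is a smooth solution $q(x-ct)$ of \eqref{system} such that
\begin{enumerate}
\item[(i)] $\inf H>0$ and $c\notin U([0,1])$;
\item[(ii)] $q$ and all its derivatives are $O(e^{-\kappa|x|})$;
\item[(iii)] $P_Y<0$ on the free surface (the Taylor sign condition).
\end{enumerate}
\end{definition}
For such a wave, the first equation in \eqref{system} gives
\begin{equation}\label{nocrit}
\psi-\psi_0=c(h-r),\qquad u-c=(U-c)/H.
\end{equation}
Thus $u-c$ has one sign and is bounded away from zero. Conversely, for a solitary wave without critical layers, $h(\cdot,r)$ is the streamline with asymptotic height $r$, and the wave solves \eqref{system}.

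From now on we fix regular solitary waves $q_1,\dots,q_N$, $N\ge2$, with distinct speeds $c_j$ and a common decay rate $\kappa$. A subscript $j$ denotes a quantity associated with $q_j$. We set
\[
q^a=\sum_j\sT_jq_j,\qquad \delta_0=\kappa\min_{i\ne j}|c_i-c_j|.
\]
For $t\ge T_0$, with $T_0>0$ large, the thickness of $q^a$ is bounded below by a positive constant.

\begin{lemma}\label{interaction}
Let $\psi^a=\psi_0+\sum_j\sT_j(\psi_j-\psi_0)$. For $\delta<\delta_0$, all integers $s,l\ge0$ and $t\ge T_0$,
\[
\|\p_t^l(\psi[q^a]-\psi^a)\|_s+\|\p_t^l(\p_tq^a+\cF(q^a))\|_s\le Ce^{-\delta t}.
\]
\end{lemma}
\begin{proof}
Let $G(r,z_1,\dots,z_N)$ be smooth and vanish whenever at most one of the vectors $z_j$ is nonzero. By Taylor's formula, $G$ is a sum of terms bilinear in $(z_i,z_j)$, $i\ne j$, with smooth coefficients. Substitute $z_j=\sT_jf_j$, where $f_j$ and its derivatives are $O(e^{-\kappa|x|})$. Then $G$ and its derivatives in $(t,x,r)$ are bounded by
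\[
C\sum_{i\ne j}e^{-\kappa|x-c_it|-\kappa|x-c_jt|},
\]
which is $O(e^{-\delta t})$ in $L^2$. The functions to which we apply this are singular at $H=0$, but they can be modified for small $H$ without effect for $t\ge T_0$.

In particular, the bound holds for
\[
\mathbf G=A[q^a]\nabla\psi^a-\nabla\psi_0-\sum_j\sT_j(A_j\nabla\psi_j-\nabla\psi_0).
\]
The data in \eqref{stream} are affine in $q$. Hence $\psi^a-\psi[q^a]$ solves \eqref{weak} with this $\mathbf G$ and $w=G_0=0$. Lemma \ref{elliptic}, applied to this problem and its time derivatives, gives the first estimate.

Next, $\p_tq^a=-\sum_j\sT_j\cF(q_j)$, and $\cF$ consists of derivatives of smooth functions of $q,h,\nabla h,\nabla\psi$ and their traces. We replace $\psi[q^a]$ by $\psi^a$ and apply the first paragraph again.
\end{proof}

\section{Linearization and Functional Analytic Formulation}

Assume $\sigma_*<\delta_0$ and fix $\sigma\in(\sigma_*,\delta_0)$. The letter $d$ denotes a large absolute integer that accounts for all losses of derivatives. It will be increased finitely many times. For $p\in C^2([T,\infty);X^s)$ put $|p(t)|_s=\max_{l\le2}\|\p_t^lp(t)\|_s$.

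A state $q=q^a+p$ on $[T,\infty)$, with $T\ge T_0$, is called \emph{admissible} if
\[
|p(t)|_{3d}\le e^{-\sigma t}\quad\text{for }t\ge T,\qquad\sup_t|p(t)|_s<\infty\quad\text{for all }s.
\]
All constants below are independent of $T$ and of the admissible state. The symbol $o(1)$ denotes a quantity that tends to zero as $t\to\infty$, with the same uniformity. We increase $T_0$ finitely many times.

For an admissible state define
\[
a=g+(\p_t+u\p_x)(v|_\Gamma),\qquad
b=\operatorname{diag}\Big(\Big[u_x-\frac{a_t+ua_x}{2a}\Big]_\Gamma,\ \frac{u_x|_\Gamma}2,\ u_x\Big).
\]
For an exact solution, $a=-P_Y|_\Gamma$. Thus $\inf a_j>0$. By Lemmas \ref{interaction} and \ref{elliptic}, for $T_0$ large, $H$ and $a$ are bounded below by positive constants, and each of the coefficients $f=A-I$, $u-U$, $a-g$, $\sqrt a-\sqrt g$, $b$ satisfies
\begin{equation}\label{split}
f=\sum_j\sT_jf_j+o(1)\ \text{ in }H^7,\qquad\|f(t)\|_s\le C_s(1+|p(t)|_{s+d}).
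\end{equation}

We consider the linearized equation
\begin{equation}\label{lin}
\p_t\dot q+\cF'(q)\dot q=(f^1,f^2),\qquad\dot q=(\dot H,\dot\xi).
\end{equation}

\begin{lemma}\label{good}
Put $\zeta=\int_0^r\dot H$, $\rho=\zeta|_\Gamma$ and $w=\dot\xi-\omega(1)\rho-\p_x(v|_\Gamma\rho)$. Put $f=\int_0^rf^1$ and $\tilde f=f^2-[\omega f+\p_x(vf)]_\Gamma$. Then \eqref{lin} is equivalent to
\begin{equation}\label{goodsys}
\begin{aligned}
\rho_t+\p_x(u\rho+\varphi)&=f&&\text{on }\Gamma,\\
w_t+\p_x(uw+a\rho-\omega(1)\varphi)&=\tilde f&&\text{on }\Gamma,\\
\zeta_t+\p_x(u\zeta+\varphi)&=f&&\text{in }\cR,
\end{aligned}
\end{equation}
where $\varphi$ is determined by
\begin{equation}\label{phi}
\operatorname{div}(A\nabla\varphi)=-\omega'\zeta,\qquad\varphi|_B=0,\qquad\p_\nu\varphi|_\Gamma=w.
\end{equation}
\end{lemma}
\begin{proof}
Dots denote variations at fixed $(x,r)$. The variation of the stream function at a fixed physical point is $\varphi=\dot\psi-u\zeta$, and that of $r$ is $-\zeta/H$. This gives the equation and the bottom condition in \eqref{phi}. Varying $\xi=\psi_Y-\eta_x\psi_X$ and using $\psi_{YY}=\omega-\psi_{XX}$, we get
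\[
\dot\xi=\p_\nu\varphi+\omega(1)\rho+\p_x(v\rho),
\]
which is the top condition. The variation of $h_t+\psi_x$ gives the third equation in \eqref{goodsys}, and its trace gives the first.

On $\Gamma$ we have $\xi=u+\eta_xv$ and $\psi_x=\eta_xu-v$. Hence the variation of the bracket in \eqref{system} is
\[
g\rho+u\dot\xi+v(\eta_x\dot u-\dot v)=g\rho+u\dot\xi+v(\dot\psi_x-u\rho_x).
\]
Differentiate the definition of $w$ in time and substitute $\rho_t=f-\dot\psi_x$. We obtain
\[
w_t+\p_x\big(g\rho+u\dot\xi-uv\rho_x+v_t\rho-\omega(1)\dot\psi\big)=\tilde f.
\]
Inserting the expressions for $\dot\xi$ and $\dot\psi$ gives the second equation. Each step is reversible.
\end{proof}

From now on we treat $\rho$, $w$ and $\zeta$ in \eqref{goodsys}--\eqref{phi} as independent unknowns. The relations $\zeta|_\Gamma=\rho$ and $\zeta|_B=0$ are recovered in Section 5.

Write the solution of \eqref{phi} as $\varphi=\mathcal Pw+\mathcal Q\zeta$. Let
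\[
\Theta=\Big(\frac{\tanh D}D\Big)^{1/2},\qquad\Lambda=\p_x\Theta,\qquad\mathcal E[f]=[\Lambda,f]\Theta^{-1}-\tfrac12f_x.
\]
The operator $\Lambda$ is skew-adjoint of order $1/2$. By Lemma \ref{dn}, $Rw=(\mathcal Pw)|_\Gamma-\Theta^2w$ is smoothing. We introduce
\[
W=(y,z,\zeta)=(\sqrt a\,\rho,\ \Theta w,\ \zeta)\in\cH^s:=H^s(\R)^2\times H^s(\cR).
\]
Then \eqref{goodsys} becomes
\begin{equation}\label{Weq}
W_t+\cL(t)W=F:=(\sqrt a\,f|_\Gamma,\ \Theta\tilde f,\ f),\qquad\cL=u\p_x+b+\cJ+\cD+\cC.
\end{equation}
Here $u$ acts on the first two components through its trace on $\Gamma$, and
\begin{align*}
\cJ W&=\big(\sqrt a\,\Lambda z,\ \Lambda(\sqrt a\,y)-\omega(1)\Lambda\Theta z,\ 0\big),\\
\cD W&=\big(0,\ 0,\ \p_x\mathcal P\Theta^{-1}z\big),\\
\cC W&=\big(\sqrt a\,\theta_x,\ \mathcal E[u|_\Gamma-U(1)]z-\omega(1)\Lambda\theta,\ \p_x\mathcal Q\zeta\big),
\end{align*}
where $\theta=\varphi|_\Gamma-\Theta^2w=Rw+(\mathcal Q\zeta)|_\Gamma$.

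The operator $\cJ$ is skew-adjoint. By Lemma \ref{elliptic}, $\mathcal P$ maps $H^{s-1/2}(\R)$ into $H^{s+1}(\cR)$ and $\mathcal Q$ gains two derivatives. Together with Lemmas \ref{dn} and \ref{comm} and interpolation, this gives, for integers $s\ge1$ and every $\e>0$,
\begin{equation}\label{orders}
\begin{gathered}
\|\cD W\|_0\le C\|z\|_0,\qquad\|\theta\|_{3/2}+\|\cC W\|_{1/2}\le C\|W\|_0,\\
\|\cD W\|_s\le C_s\big(\|\p_x^sz\|_0+(1+|p|_{s+d})\|z\|_0\big),\\
\|\cC W\|_s\le\e\|W\|_s+C_{s,\e}(1+|p|_{s+d})\|W\|_0.
\end{gathered}
\end{equation}

For the laminar state $q=0$ we write $\cL_0=U\p_x+\cJ_0+\cD_0+\cC_0$. This is a Fourier multiplier. Its symbol $\cL_0(k)$ is a bounded operator on $\mathfrak h=\mathbb C^2\times L^2(0,1)$.

\begin{lemma}\label{flat}
The symbols $\cL_0(k)$ and $\cC_0(k)$ are norm continuous in $k$. The operator $\cC_0(k)$ is compact with norm $O(\la k\ra^{-1/2})$, and the spectrum of $\cL_0(k)$ lies in $\{|\operatorname{Re}\lambda|\le\sigma_*\}$.
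\end{lemma}
\begin{proof}
The inverse of $k^2-\p_r^2$ with the conditions $\varphi(0)=\varphi'(1)=0$ is compact and norm continuous in $k$. This gives the continuity and the compactness, and the decay follows from \eqref{orders}.

We have $\cL_0(0)=0$. For $k\ne0$, $\cL_0(k)$ is a compact perturbation of the skew-adjoint operator $ikU$. So its spectrum off the imaginary axis consists of eigenvalues $ikc$ with $c\notin\R$. By \eqref{goodsys}, an eigenvector satisfies
\[
(U-c)\zeta=-\varphi,\qquad(U(1)-c)\rho=-\varphi(1),\qquad(U(1)-c)\varphi'(1)+g\rho=\omega(1)\varphi(1).
\]
Together with \eqref{phi}, this says that $\varphi$ is a nontrivial solution of \eqref{rayleigh}.
\end{proof}

\section{Weighted Energies and Compactness}

We shall solve \eqref{Weq} backward from $t=\infty$, so we need upper bounds for minus the time derivative of an energy. We treat in turn the top-order terms produced by the waves, the current, and the remaining compact terms. Put $\beta(t,x)=\sup_r(|u_x|+|b|)$.

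\begin{lemma}\label{weight}
Given $\e,C_*>0$, there are nonnegative $\mu_j\in C_c^\infty(\R)$ such that $m=1+\sum_j\sT_j\mu_j$ satisfies, for all sufficiently large $t$,
\begin{equation}\label{ghost}
C_*\beta m-\tfrac12(m_t+um_x)\le\e m\qquad\text{in }\overline\cR.
\end{equation}
\end{lemma}
\begin{proof}
Choose $L$ with $C_*\beta_j\le\e/4$ for $|x|\ge L$. By \eqref{nocrit}, $0<m_0\le|u_j-c_j|\le m_1$ for some constants $m_0,m_1$.

Suppose that $u_j-c_j>0$. Take $\pi_j\in C_c^\infty(\R)$ with $\pi_j\ge0$ and
\[
\pi_j'\ge2C_*\max\beta_j/m_0\ \text{ on }[-L,L],\qquad\pi_j'\ge-\e/(2m_1)\ \text{ on }\R.
\]
Such a function rises across $[-L,L]$ and then returns slowly to zero. It satisfies
\[
C_*\beta_j-\tfrac12(u_j-c_j)\pi_j'\le\e/2.
\]
If $u_j-c_j<0$, we use the mirror image of this construction. Set $\mu_j=e^{\pi_j}-1$.

For large $t$ the supports of the $\sT_j\mu_j$ are disjoint, and $m_t+um_x=(u-c_j)m\,\sT_j\pi_j'$ on the $j$-th one. Now \eqref{ghost} follows from \eqref{split}.
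\end{proof}

In the rest of this section we put $\e=\sigma/4$ and fix the weight $m$ given by $C_*=1$. We equip $\cH^0$ and $\mathfrak h$ with the inner product whose norm is
\[
\|W\|^2=\|y\|_0^2+\|z\|_0^2+\nu^2\|\zeta\|_0^2.
\]
By \eqref{orders}, $|\la\cD W,mW\ra|\le C\nu\|W\|^2$ with $C$ independent of $\nu$. We fix $\nu>0$ so small that
\begin{equation}\label{Dsmall}
|\la\cD W,mW\ra|\le\e\|W\|^2.
\end{equation}

\begin{lemma}\label{lyap}
There is a norm continuous, compactly supported symbol $M(k)$, whose values are compact nonnegative operators on $\mathfrak h$, such that $M=M(D)$ satisfies
\[
\la\cC_0W,W\ra+\la\cL_0W,MW\ra\le\e\|W\|^2+\sigma\la MW,W\ra.
\]
\end{lemma}
\begin{proof}
Let $Z(k)$ be the positive part of $\cC_0(k)+\cC_0(k)^*-2\e$. By Lemma \ref{flat}, it is compact, continuous in $k$, and zero for large $|k|$. It satisfies
\[
\la\cC_0W,W\ra\le\e\|W\|^2+\tfrac12\la Z(D)W,W\ra.
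\]
Fix $\sigma'\in(\sigma_*,\sigma)$. By Lemma \ref{flat} and the Cauchy integral formula, $\|e^{\tau\cL_0(k)}\|\le Ce^{\sigma'\tau}$ for $\tau\ge0$, uniformly for bounded $k$. Define
\[
M(k)=\int_0^\infty e^{-2\sigma\tau}e^{\tau\cL_0(k)^*}Z(k)e^{\tau\cL_0(k)}\,d\tau.
\]
Integrating the derivative of the integrand gives $\cL_0^*M+M\cL_0=2\sigma M-Z$, and the inequality follows. Since $M(-k)=\overline{M(k)}$, the operator $M$ preserves real functions.
\end{proof}

The energy
\[
E=\la(m+M)W,W\ra
\]
is uniformly equivalent to $\|W\|^2$. If $W_t+\cL W=0$, then integration by parts gives
\begin{align*}
-\tfrac12E'={}&\big\la\big(mb-\tfrac12mu_x-\tfrac12(m_t+um_x)\big)W,W\big\ra+\la\cD W,mW\ra\\
&+\la\cC_0W,W\ra+\la\cL_0W,MW\ra+\mathfrak r(t,W),
\end{align*}
where
\[
\mathfrak r(t,W)=\tfrac12\la[m,\cJ]W,W\ra+\la(m\cC-\cC_0)W,W\ra+\la(\cL-\cL_0)W,MW\ra.
\]
We have $|\mathfrak r|\le C\|W\|^2$, by \eqref{orders}, Lemma \ref{comm} and the compact support of $M(k)$. Using \eqref{ghost}, \eqref{Dsmall}, Lemma \ref{lyap} and $m\ge1$, we find for $t\ge T_0$ that
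\begin{equation}\label{Eineq}
-\tfrac12E'\le\sigma E-\e\|W\|^2+\mathfrak r(t,W).
\end{equation}

\begin{lemma}\label{compact}
Let $t_n\to\infty$, and let $W_n$ be bounded in $\cH^0$ with $W_n(\cdot+c_jt_n)\rightharpoonup0$ for every $j$. Then $\mathfrak r(t_n,W_n)\to0$, for any choice of an admissible state for each $n$.
\end{lemma}
\begin{proof}
Call a bounded sequence \emph{evanescent} if it has the stated weak convergence. Bounded Fourier multipliers preserve this property. We use the following principle. Let $\mathsf K[f]$ be a compact operator that depends linearly and boundedly on $f\in H^7$ (on $f\in H^6$ for traces), and is covariant under translations. If $f$ is one of the coefficients in \eqref{split}, or $m-1$, then $\mathsf K[f(t_n)]$ maps evanescent sequences to sequences that tend to zero in norm. Indeed, this holds for each summand $\sT_jf_j$, and the error in \eqref{split} tends to zero.

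\emph{Step 1: the commutator.} By Lemma \ref{comm} and the principle, $[m,\Lambda]z_n$ and $[m,\Lambda\Theta]z_n$ tend to zero in $L^2$. The first term of $\mathfrak r$ equals
\[
\la\sqrt a\,[m,\Lambda]z_n,y_n\ra-\tfrac12\omega(1)\la[m,\Lambda\Theta]z_n,z_n\ra,
\]
so it tends to zero.

\emph{Step 2: the elliptic problem.} Let $\varphi_n$ solve \eqref{phi} with the data of $W_n$, and let $\varphi_n^0$ solve the same problem with $A=I$. Then $\nabla\varphi_n^0$ is evanescent in $L^2$. By Rellich's theorem and the principle, $(A-I)\nabla\varphi_n^0\to0$ in the dual of $H^1(\cR)$.

Let $\chi_n$ solve \eqref{weak} with $G_0=\varphi_n-\varphi_n^0$ and $w=\mathbf G=0$. Then $\|\chi_n\|_2\le C\|\varphi_n-\varphi_n^0\|_0$ and
\[
\|\varphi_n-\varphi_n^0\|_0^2=\int_\cR A\nabla(\varphi_n-\varphi_n^0)\cdot\nabla\chi_n=-\int_\cR(A-I)\nabla\varphi_n^0\cdot\nabla\chi_n.
\]
Hence $\varphi_n-\varphi_n^0\to0$ in $L^2(\cR)$. The same argument applies separately to the two parts $\mathcal Pw_n$ and $\mathcal Q\zeta_n$.

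\emph{Step 3: the operator $\cC$.} The difference $\varphi_n-\varphi_n^0$ is bounded in $H^1(\cR)$, so its trace $\theta_n-\theta_n^0$ tends to zero in $L^2(\R)$. This trace is bounded in $H^{3/2}$, so it tends to zero in $H^1$. Similarly, $(\mathcal Q-\mathcal Q_0)\zeta_n$ is bounded in $H^2$ and tends to zero in $H^1$.

The principle also gives $(\sqrt a-\sqrt g)\p_x\theta_n^0\to0$ and $\mathcal E[u|_\Gamma-U(1)]z_n\to0$ in $L^2$. Therefore $(\cC-\cC_0)W_n\to0$ in $\cH^0$. Finally $(m-1)\cC_0W_n\to0$, because $\cC_0W_n$ is evanescent and bounded in $\cH^{1/2}$. So the second term of $\mathfrak r$ tends to zero.

\emph{Step 4: the operator $M$.} Let $G(k)$ be continuous and compactly supported, with compact values on $\mathfrak h$. Then $fG(D)$ is compact for $f\in H^2$, since $G$ is a uniform limit of symbols of finite rank, for which the product is Hilbert--Schmidt. Thus the coefficients in \eqref{split} and their first derivatives, multiplied by $MW_n$, $\p_xMW_n$ or $\Lambda MW_n$, tend to zero in $L^2$.

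After integration by parts, this disposes of the contributions of $(u-U)\p_x$, $b$ and $\cJ-\cJ_0$ to the third term of $\mathfrak r$. The contribution of $\cD-\cD_0$ is the pairing of $(\mathcal P-\mathcal P_0)w_n$ with the bounded sequence $\p_xMW_n$, and tends to zero by Step 2. The contribution of $\cC-\cC_0$ tends to zero by Step 3.
\end{proof}

Choose smooth functions $e_1,e_2,\dots$, compactly supported in $x$, whose span is dense in $\cH^0$. Define
\[
\ell_{jl}(t)W=\la W,\ \sT_j(1+\mu_j+M)e_l\ra,\qquad
\cS(t)W=n\sum_{j=1}^N\sum_{l=1}^n(\ell_{jl}(t)W)\,\sT_je_l,
\]
where the integer $n$ is chosen in the next proposition. The operator $\cS(t)$ has finite rank and maps $\cH^0$ boundedly into every $\cH^s$.

\begin{prop}\label{damped}
There are $n$ and $T_0$ such that every solution of $W_t+(\cL-\cS)W=0$ satisfies
\[
\|W(t)\|\le Ce^{\sigma(t'-t)}\|W(t')\|\qquad\text{for }T\le t\le t'.
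\]
\end{prop}
\begin{proof}
We claim that for some $n$, all $t\ge n$ and all $W$,
\begin{equation}\label{finite}
\mathfrak r(t,W)\le\e\|W\|^2+n\sum_{j\le N,\ l\le n}|\ell_{jl}(t)W|^2.
\end{equation}
Otherwise there are $t_n\ge n$, admissible states and unit vectors $W_n$ that violate \eqref{finite}. Since $\mathfrak r$ is bounded, $\ell_{jl}(t_n)W_n\to0$ for all $j$ and $l$. The operator $1+\mu_j+M$ is invertible, so the vectors $(1+\mu_j+M)e_l$ have dense span. Thus $W_n$ is evanescent. But $\mathfrak r(t_n,W_n)>\e$, which contradicts Lemma \ref{compact}.

Fix such an $n$. Take $T_0\ge n$ so large that $m=1+\sT_j\mu_j$ on the support of $\sT_je_l$ for $l\le n$. Then
\[
\la\cS W,(m+M)W\ra=n\sum|\ell_{jl}W|^2.
\]
For the damped equation this quantity is subtracted from the right side of \eqref{Eineq}. By \eqref{finite} we get $-\frac12E'\le\sigma E$, and the estimate follows.
\end{proof}

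\section{Solvability of the Linearized Problem}

Let $\delta>\sigma$ and $\|F\|_{s,\delta}=\sup_{t\ge T}e^{\delta t}\|F(t)\|_s$. The energy estimates in the next proof, taken with $m=1$, and Friedrichs regularization in $x$ show that the damped equation is well posed in every $\cH^s$ on bounded time intervals. Let $\Phi(t,t')$ be its evolution operator, and put
\[
\mathcal GF(t)=-\int_t^\infty\Phi(t,t')F(t')\,dt'.
\]
By Proposition \ref{damped}, $\|\mathcal GF\|_{0,\delta}\le C\|F\|_{0,\delta}$, and $W=\mathcal GF$ solves $W_t+(\cL-\cS)W=F$.

\begin{prop}\label{tame}
For every integer $s\ge1$,
\[
\|\mathcal GF\|_{s,\delta}\le C_s\Big(\|F\|_{s,\delta}+\big(1+\sup_t|p(t)|_{s+d}\big)\|F\|_{0,\delta}\Big).
\]
\end{prop}
\begin{proof}
Let $W$ be a smooth solution of $W_t+(\cL-\cS)W=F$. Let $m$ now be the weight of Lemma \ref{weight} with $C_*=s+2$ and $\e=\sigma/4$. For a small $\nu_s\in(0,1)$, put
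\[
W^s=\Big(\p_x^sy,\ \p_x^sz,\ \big(\nu_s^{i+1}\p_x^{s-i}\p_r^i\zeta\big)_{0\le i\le s}\Big).
\]
Then $\|W^s\|_0+\|W\|_0$ is equivalent to $\|W\|_s$. Write $\mathsf N=(1+|p|_{s+d})\|W\|_0$. By Leibniz's rule,
\[
(\p_t+u\p_x+\cJ)W^s=I_1+I_2+I_3,
\]
where the terms are grouped as follows.

The term $I_1$ contains the products of $b$ or $u_x$ with an entry of $W^s$. Each of its components is bounded pointwise by $(s+1)\beta$ times the same component of $W^s$.

The term $I_2$ contains $i\nu_s^{i+1}u_r\p_x^{s-i+1}\p_r^{i-1}\zeta$ and the derivatives of $\cD W$. Each of these carries a spare factor $\nu_s$. By \eqref{orders},
\[
\|I_2\|_0\le C_s\nu_s\|W^s\|_0+C_s\mathsf N,
\]
with $C_s$ independent of $\nu_s$. We fix $\nu_s$ so that $C_s\nu_s\max m\le\sigma/4$.

The term $I_3$ contains the derivatives of $F$, $\cC W$ and $\cS W$, and the remaining commutators. The latter are bounded by sums of products $\|f\|_{l+4}\|W\|_{s-l}$ with $\frac12\le l\le s$, where $f$ is a coefficient from \eqref{split} or a smooth function of $r$ alone (measured in $C^{s+1}$). By interpolation and Young's inequality,
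\[
\|f\|_{l+4}\|W\|_{s-l}\le C\|W\|_s^{1-l/s}\big(\|f\|_{s+4}\|W\|_0\big)^{l/s}\le\e'\|W\|_s+C_{\e'}\mathsf N
\]
for every $\e'>0$. With \eqref{orders}, we conclude that
\[
\|I_3\|_0\le\e'\|W^s\|_0+C(\|F\|_s+\mathsf N)
\]
for every $\e'>0$, with $C$ depending on $s$ and $\e'$.

Now pair the equation with $mW^s$. The transport term and $I_1$ are controlled by \eqref{ghost}. By Lemma \ref{comm}, the symmetric operator $[m,\cJ]$ maps $H^{-1/2}$ to $L^2$, so its contribution is handled like $I_3$. Taking $\e'$ small, we find that $N_s=\|\sqrt m\,W^s\|_0$ satisfies
\[
-N_s'\le\sigma N_s+C_s(\|F\|_s+\mathsf N)\qquad\text{for }t\ge T_s,
\]
where $T_s$ is the threshold in Lemma \ref{weight}. For $T\le t\le T_s$ the same inequality holds with $\sigma$ replaced by a constant $C_s$. This costs only a factor $e^{C_sT_s}$, which is independent of $T$.

Apply these inequalities to the solution with $W(T')=0$, and integrate backward, using $\delta>\sigma$ and $\|W\|_{0,\delta}\le C\|F\|_{0,\delta}$. Letting $T'\to\infty$ completes the proof.
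\end{proof}

We now remove the damping. Let $\mathbf x(t)\in\R^{Nn}$, and put
\begin{equation}\label{ansatz}
W=\mathcal G\Big(F-n\sum_{j,l}\mathbf x_{jl}\sT_je_l\Big).
\end{equation}
This function solves \eqref{Weq} if $\mathbf x_{jl}=\ell_{jl}W$ for all $j,l$. That condition is the Volterra system
\begin{equation}\label{volterra}
\mathbf x(t)-\int_0^\infty\cK(t,\tau)\mathbf x(t+\tau)\,d\tau=\ell(t)\mathcal GF(t),
\end{equation}
whose kernel has the entries
\[
\cK_{jl,j'l'}(t,\tau)=n\,\ell_{jl}(t)\,\Phi(t,t+\tau)\big[e_{l'}(\cdot-c_{j'}(t+\tau))\big].
\]
Proposition \ref{damped} gives $|\cK(t,\tau)|\le Ce^{\sigma\tau}$.

\begin{lemma}\label{limit}
There is a continuous matrix function $\cK_\infty$, independent of the admissible state, such that $\cK(t,\tau)=\cK_\infty(\tau)+o(1)$ uniformly for bounded $\tau$.
\end{lemma}
\begin{proof}
Let $\cL_j$ be the operator \eqref{Weq} for the single wave $q_j$ at time zero. Let $\cS_j$ be the $j$-th block of $\cS(0)$. Let $W^{jl}$ solve the autonomous problem
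\[
\p_\tau W^{jl}=(\cL_j-c_j\p_x-\cS_j)W^{jl},\qquad W^{jl}(0)=e_l.
\]
For bounded $\tau$, this solution stays in a compact subset of every $\cH^s$. For fixed $t'$ put $W^a(t)=W^{jl}(t'-t)(\cdot-c_jt)$. This function solves the damped equation for the single wave $\sT_jq_j$.

We claim that $W^a_t+(\cL-\cS)W^a=o(1)$ in $\cH^0$, uniformly for bounded $t'-t$. By \eqref{split}, the coefficients of $\cL$ are bounded and converge to those of $\cL_j$ locally uniformly in the frame of the $j$-th wave. This handles all terms composed of multiplications and fixed Fourier multipliers.

For the nonlocal terms, let $\varphi$ and $\varphi_j$ solve \eqref{phi} with the data of $W^a$ and with the matrices $A$ and $\sT_jA_j$, respectively. Then
\[
\|\varphi-\varphi_j\|_1\le C\|(A-\sT_jA_j)\nabla\varphi_j\|_0=o(1).
\]
Both functions are bounded in $H^3$, so the difference is $o(1)$ in $H^2$. Finally, the blocks of $\cS$ with index different from $j$ give $o(1)$, because the corresponding translates move apart. This proves the claim.

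Duhamel's formula and Proposition \ref{damped} now give $\Phi(t,t')W^a(t')=W^a(t)+o(1)$. So the lemma holds with the block diagonal matrix whose entries are $n\la W^{jl'}(\tau),(1+\mu_j+M)e_l\ra$.
\end{proof}

It follows that $|\cK_\infty(\tau)|\le Ce^{\sigma\tau}$. The function
\[
\Delta(\lambda)=\det\Big(I-\int_0^\infty\cK_\infty(\tau)e^{-\lambda\tau}\,d\tau\Big)
\]
is holomorphic for $\operatorname{Re}\lambda>\sigma$ and tends to $1$ as $\lambda\to+\infty$. Hence the set $\Sigma$ of real parts of its zeros is countable.

Let $\cX^s$ and $\cY^s$ be the spaces of $X^s$-valued functions on $[T,\infty)$, of class $C^2$ and $C^1$ respectively, for which the following norms are finite:
\[
\|p\|_{\cX^s}=\max_{l\le2}\|\p_t^lp\|_{s,\delta},\qquad\|\mathbf f\|_{\cY^s}=\max_{l\le1}\|\p_t^l\mathbf f\|_{s,\delta}.
\]
If $p\in\cX^\infty$ and $\|p\|_{\cX^{3d}}\le1$, then $q^a+p$ is admissible.

\begin{prop}\label{inverse}
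Let $\delta>\sigma$ with $\delta\notin\Sigma$, and let $T$ be sufficiently large. For every $p\in\cX^\infty$ with $\|p\|_{\cX^{3d}}\le1$, there is a linear map $\mathbf f\mapsto\dot q$ from $\cY^\infty$ to $\cX^\infty$ such that $\dot q$ solves \eqref{lin} with $q=q^a+p$ and right side $\mathbf f$. It satisfies
\[
\|\dot q\|_{\cX^s}\le C_s\big(\|\mathbf f\|_{\cY^{s+d}}+\|p\|_{\cX^{s+d}}\|\mathbf f\|_{\cY^d}\big)\qquad\text{for all }s.
\]
\end{prop}
\begin{proof}
After we multiply $\mathbf x$ by $e^{\delta t}$, equation \eqref{volterra} takes the form $(I-\mathsf V)\mathbf x=\mathbf x_0$ in $C_b([T,\infty))$, where $\mathsf V$ has the kernel $\cK(t,\tau)e^{-\delta\tau}$. Let $\mathsf V_\infty$ be the operator with the kernel $\cK_\infty(\tau)e^{-\delta\tau}$, which is integrable.

Since $\Delta$ has no zeros on the line $\operatorname{Re}\lambda=\delta$, Wiener's lemma \cite[Chapter 2]{gls} shows that $I-\mathsf V_\infty$ is invertible on $C_b(\R)$. The value of $\mathsf V_\infty\mathbf x$ at time $t$ involves only later times. So if we extend the data by a constant, invert on $\R$, and restrict to $[T,\infty)$, we obtain a right inverse $\mathsf Z$ on the half line. Its norm is bounded independently of $T$.

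By Lemma \ref{limit} and the bound $Ce^{(\sigma-\delta)\tau}$ on both kernels, $\|\mathsf V-\mathsf V_\infty\|\to0$ as $T\to\infty$. For large $T$, the operator
\[
(I-\mathsf V)\mathsf Z=I-(\mathsf V-\mathsf V_\infty)\mathsf Z
\]
is therefore invertible by a Neumann series. This gives a solution of \eqref{volterra} with $\sup_te^{\delta t}|\mathbf x(t)|\le C\|F\|_{0,\delta}$. The function \eqref{ansatz} then solves \eqref{Weq}. Since the $e_l$ are smooth, it satisfies the estimate of Proposition \ref{tame}.

Next we check the compatibility conditions. The functions $\zeta|_\Gamma-\rho$ and $\zeta|_B$ solve
\[
\chi_t+\p_x(u\chi)=0,
\]
with $u$ evaluated on $\Gamma$ and on $B$ respectively. Here we use that $\varphi$ and $f$ vanish on $B$. With the weight of Section 4, \eqref{ghost} gives
\[
-\frac d{dt}\int m\chi^2\le2\sigma\int m\chi^2.
\]
Since $\|\chi(t)\|_0=O(e^{-\delta t})$ and $\delta>\sigma$, both functions vanish.

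By Lemma \ref{good}, the pair
\[
\dot q=\big(\zeta_r,\ w+\omega(1)\rho+\p_x(v|_\Gamma\rho)\big)
\]
solves \eqref{lin}. The passages from $\mathbf f$ to $F$ and from $W$ to $\dot q$ lose a fixed number of derivatives and obey tame product estimates. The time derivatives are given by
\[
\dot q_t=\mathbf f-\cF'(q)\dot q,\qquad\dot q_{tt}=\mathbf f_t-\cF''(q)[q_t,\dot q]-\cF'(q)\dot q_t,
\]
and are estimated by \eqref{Ftame}. After increasing $d$, we obtain the stated bound.
\end{proof}

\section{Multi-solitary Waves and Main Result}

We use the Nash--Moser theorem in the following form, due to Saint Raymond \cite{sr}. His proof uses only the smoothing operators on the first scale.

\begin{theorem}\label{nm}
Let $\cX^s$ and $\cY^s$, $s=0,1,\dots$, be decreasing scales of Banach spaces. Suppose that there are operators $S_\vartheta:\cX^0\to\cX^\infty$, $\vartheta>1$, such that for $s\le s'$,
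\[
\|S_\vartheta p\|_{s'}\le C_{s,s'}\vartheta^{s'-s}\|p\|_s,\qquad\|p-S_\vartheta p\|_s\le C_{s,s'}\vartheta^{s-s'}\|p\|_{s'}.
\]
Let $\Xi$ be a twice differentiable map from $\{p\in\cX^\infty:\|p\|_{3d}<1\}$ to $\cY^\infty$. Suppose that on this set $\Xi'(p)$ has a right inverse $\Psi(p)$, and that for all $s\ge d$,
\begin{gather*}
\|\Xi(p)\|_s\le C_s(1+\|p\|_{s+d}),\qquad\|\Xi'(p)p_1\|_{2d}\le C\|p_1\|_{3d},\\
\|\Xi''(p)[p_1,p_2]\|_{2d}\le C\|p_1\|_{3d}\|p_2\|_{3d},\\
\|\Psi(p)\mathbf f\|_s\le C_s\big(\|\mathbf f\|_{s+d}+\|p\|_{s+d}\|\mathbf f\|_{2d}\big).
\end{gather*}
If $\|\Xi(0)\|_{2d}$ is smaller than a positive number that depends only on $d$ and on finitely many of these constants, then $\Xi(p)=0$ for some $p\in\cX^\infty$.
\end{theorem}

We can now prove the main result.

\begin{theorem}\label{main}
Let $g>0$ and $U\in C^\infty([0,1])$. Let $q_1,\dots,q_N$ be regular solitary waves on the current $U$, with distinct speeds $c_j$ and decay rate $\kappa$. Assume that the current is linearly stable or, more generally, that
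\[
\sigma_*<\delta_0=\kappa\min_{i\ne j}|c_i-c_j|.
\]
Then for every $\delta<\delta_0$ there are $T>0$ and a smooth solution of the Euler equations \eqref{euler} on $[T,\infty)$ such that, for all $s$ and all $t\ge T$,
\[
\Big\|\eta(t)-1-\sum_j\big(\eta_j(\cdot-c_jt)-1\big)\Big\|_{H^s(\R)}\le C_se^{-\delta t}.
\]
The same estimate holds in $H^s(\cR)$ for $h-r$, $u-U(r)$ and $v$, expressed in the layer coordinates $(x,r)$.
\end{theorem}
\begin{proof}
Fix $\sigma\in(\sigma_*,\delta_0)$. Since $\Sigma$ is countable, we may increase $\delta$ so that $\sigma<\delta<\delta_0$ and $\delta\notin\Sigma$. On the spaces $\cX^s$ and $\cY^s$ of Section 5, define
\[
\Xi(p)=\p_t(q^a+p)+\cF(q^a+p).
\]
The usual smoothing operators on $X^s$, given by extension in $r$ and a Fourier cutoff, act at each fixed time. They give smoothing operators on $\cX^s$ with constants independent of $T$.

Choose $\delta'\in(\delta,\delta_0)$. By Lemma \ref{interaction},
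\[
\|\Xi(0)\|_{\cY^s}\le C_se^{-(\delta'-\delta)T}.
\]
We have
\[
\Xi(p)=\Xi(0)+p_t+\int_0^1\cF'(q^a+\vartheta p)p\,d\vartheta,
\]
and $q^a$ and its time derivatives are bounded in every $X^s$. So \eqref{Ftame} gives the first three estimates in Theorem \ref{nm}. Proposition \ref{inverse} gives the right inverse and the fourth estimate. All the constants are independent of $T$.

For $T$ large, Theorem \ref{nm} therefore provides $p\in\cX^\infty$ such that $q=q^a+p$ solves \eqref{system}. The equation shows that $q$ is smooth in time, and Lemma \ref{equiv} gives a solution of \eqref{euler}. The estimates follow from $p\in\cX^\infty$ and Lemmas \ref{interaction} and \ref{elliptic}.
\end{proof}

The positions of the waves are arbitrary, since a translate of a regular solitary wave is again one. The equations are invariant under $(t,X,v)\mapsto(-t,-X,-v)$, which preserves the current. So the theorem also gives solutions on $(-\infty,-T]$ that converge to a sum of incoming waves as $t\to-\infty$.

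We now apply the theorem to the waves of \cite{cwz}. There the stream function in the frame of the wave solves $\Delta\Psi=-\gamma(\Psi)$. For real analytic $\gamma$ with $\gamma\ge0$, $\gamma'\le0$ and a unidirectional laminar flow, that paper constructs a global curve of solitary waves. The curve approaches a wave of extreme form \cite[Theorems 2.3 and 2.4]{cdwz}.

\begin{corollary}\label{cor}
Every wave on such a curve is a regular solitary wave, and its current is linearly stable. Hence it forms a multi-solitary solution with any finite collection of regular solitary waves on the same current, provided that all the speeds are distinct.

In particular, take finitely many waves from the irrotational curve $\gamma=0$, on water that is at rest at infinity, and let each travel to the left or to the right. If their velocities are distinct, the conclusion of Theorem \ref{main} holds.
\end{corollary}
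\begin{proof}
In the frame of the wave we have $c=0$, $U>0$, $U'=-\gamma\le0$ and $U''=-\gamma'U\ge0$. So Lemma \ref{stable} applies. Its hypothesis is preserved by changes of frame, changes of the time scale and reflection.

By \cite[Proposition 4.1, (4.2) and Corollary 4.2]{cdwz}, each wave on the curve satisfies $\inf u>0$, its surface is a graph, and the outward normal derivative of the pressure is negative on the surface. This gives (i) and (iii) in Definition \ref{regular}.

It remains to check (ii). The function $h$ solves the uniformly elliptic, oblique problem of Dubreil-Jacotin, so all its derivatives of positive order are bounded, by Schauder theory. The function $h_x$ tends to zero at infinity and vanishes on $B$. It solves a linear problem whose coefficients converge, as $|x|\to\infty$, to those of
\[
\p_r\big((U-c)^2f_r\big)+(U-c)^2f_{xx}=0\ \text{ in }\cR,\qquad(U-c)^2f_r=gf\ \text{ on }\Gamma.
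\]
The waves on the curve are supercritical, that is, $g\int_0^1(U-c)^{-2}<1$. Hence, for small $\e>0$ and all sufficiently small $\kappa\ge0$, the function
\[
e^{-\kappa|x|}\Big(\e+\int_0^r\frac{1-\e r'}{(U(r')-c)^2}\,dr'\Big)
\]
is a positive strict supersolution for large $|x|$. The case $\kappa=0$ shows that the maximum principle holds in that region. Comparison then gives $h_x=O(e^{-\kappa|x|})$ for some $\kappa>0$. Integration in $x$, interpolation and \eqref{nocrit} give (ii) with a smaller rate.

When $\gamma=0$, all the waves on the curve can be placed on the current $U=0$ with the same gravity, by changing the frame and the time scale. Reflection reverses the direction of travel.
\end{proof}

We end with an example with non-constant vorticity.

\begin{example}
Let $U(Y)=2Y-Y^2$ be the parabolic current, which is linearly stable by Lemma \ref{stable}. For each $c>1$, the profile $c-U$ defines a smooth vorticity function. After a reflection, \cite[Theorem 4.3]{cwz} gives small solitary waves of speed $c$ for all $g$ in an open interval $I_c$ with right endpoint $\big(\int_0^1(U-c)^{-2}\big)^{-1}$. Conditions (i) and (iii) hold for these waves because they are small, and (ii) holds by the preceding proof.

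The right endpoints fill $(0,\infty)$, and every open interval contains a rational number. Hence, for a dense set of values of $g$, there are uncountably many speeds $c$ with $g\in I_c$. Theorem \ref{main} applies to any finite set of the corresponding waves. The same argument works for every linearly stable smooth current.
\end{example}

\appendix
\section{Elliptic and Commutator Estimates}

Throughout this appendix, constants depend on a positive lower bound for $H$ and an upper bound for $\|H-1\|_6$. Consider the problem of finding $\varphi\in H^1(\cR)$ with $\varphi|_B=0$ such that
\begin{equation}\label{weak}
\int_\cR A\nabla\varphi\cdot\nabla\chi=\int_\Gamma w\chi+\int_\cR(G_0\chi+\mathbf G\cdot\nabla\chi)
\end{equation}
for all $\chi\in H^1(\cR)$ with $\chi|_B=0$.

\begin{lemma}\label{elliptic}
Problem \eqref{weak} has a unique solution. With $\mathsf N=\|w\|_{-1/2}+\|G_0\|_0+\|\mathbf G\|_0$, it satisfies $\|\varphi\|_1\le C\mathsf N$ and, for integers $s\ge1$,
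\[
\|\varphi\|_{s+1}\le C_s\big(\|w\|_{s-1/2}+\|G_0\|_{s-1}+\|\mathbf G\|_s+\|H-1\|_{s+5}\mathsf N\big).
\]
The maps $q\mapsto\psi-\psi_0$, $u-U$, $v$, $\cF(q)$ are smooth. For $\|q\|_d$ bounded and $1\le l\le3$, each of them satisfies
\begin{equation}\label{Ftame}
\|\cF^{(l)}(q)[p_1,\dots,p_l]\|_s\le C_s\sum_i\big(\|p_i\|_{s+d}+\|q\|_{s+d}\|p_i\|_d\big)\prod_{i'\ne i}\|p_{i'}\|_d.
\end{equation}
\end{lemma}
\begin{proof}
Existence and the first bound follow from Poincar\'e's inequality and the Lax--Milgram lemma. The second bound is the standard tame estimate in a strip; see \cite[Section 2]{lannes}. One differentiates \eqref{weak} in $x$, recovers the $r$-derivatives from the equation, and bounds the commutators by the product and interpolation inequalities.

The function $\psi-\psi_0$ solves \eqref{weak} with
\[
w=\xi-U(1),\qquad G_0=-(H-1)\omega,\qquad\mathbf G=-(A-I)\nabla\psi_0.
\]
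It depends smoothly on $q$, by the implicit function theorem. Its derivatives with respect to $q$ solve problems of the same type, whose data are products of derivatives of $A$ and lower derivatives of $\psi$. Induction on $l$ and the product inequality give \eqref{Ftame}.
\end{proof}

\begin{lemma}\label{dn}
The operator $Rw=(\mathcal Pw)|_\Gamma-\Theta^2w$ satisfies
\[
\|Rw\|_s\le C_s\|\eta-1\|_{s+3}\|w\|_{-1/2}\qquad\text{for integers }s\ge0.
\]
\end{lemma}
\begin{proof}
In physical variables, $\mathcal Pw$ is harmonic and vanishes on the bed. Let $\phi$ be its trace on the surface. Green's formula, with the Dirichlet Green function of the upper half plane, gives
\[
\tfrac12\phi(x)+\int k_2(x,x')\phi(x')\,dx'=\int k_1(x,x')w(x')\,dx'.
\]
With $Q=(\eta(x)-\eta(x'))/(x-x')$ and $S=\eta(x)+\eta(x')$, the kernels are
\begin{align*}
k_1&=\frac1{4\pi}\log\frac{(x-x')^2+S^2}{(x-x')^2}-\frac1{4\pi}\log(1+Q^2),\\
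k_2&=\frac1{2\pi}\,\frac{S-\eta_x(x')(x'-x)}{(x-x')^2+S^2}+\frac1{2\pi}\p_{x'}\arctan Q.
\end{align*}
For $\eta=1$ these are the kernels $k_1^0$ and $k_2^0$ of the multipliers $(1-e^{-2|D|})/(2|D|)$ and $e^{-2|D|}/2$. Subtracting the flat operators, we get
\[
\tfrac12(1+e^{-2|D|})Rw=\int(k_1-k_1^0)w\,dx'-\int(k_2-k_2^0)\phi\,dx'.
\]
By Plancherel's theorem, $\|Q\|_{H^s(\R^2)}\le C\|\eta-1\|_{s+1/2}$. Since $Q$ is bounded and $S$ is bounded below, Moser's inequality gives
\[
\|k_i-k_i^0\|_{H^{s+1}(\R^2)}\le C_s\|\eta-1\|_{s+3}.
\]
Finally, $\|\phi\|_{1/2}\le C\|w\|_{-1/2}$ by Lemma \ref{elliptic}, and the claim follows.
\end{proof}

\begin{lemma}\label{comm}
Let $f\in H^6(\R)$, and let $\mathsf K$ be one of $[\Lambda,f]$, $[\Lambda\Theta,f]$ and $\mathcal E[f]$. Then $\mathsf K$ is compact on $L^2$, and for $s\ge1$,
\[
\|\mathsf Kz\|_{1/2}\le C\|f\|_6\|z\|_0,\qquad
\|\mathsf Kz\|_s\le C_s\big(\|f\|_6\|z\|_{s-1/2}+\|f\|_{s+6}\|z\|_0\big).
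\]
\end{lemma}
\begin{proof}
The symbol $\Lambda(k)=ik\Theta(k)$ is smooth of order $1/2$, and $\Lambda(k)\Theta(k)=i\tanh k$. Moreover,
\[
\frac{\Lambda'(k)}{\Theta(k)}=\frac i2+\frac{ik}{\sinh2k}.
\]
By Taylor's formula, each of the three operators has a Fourier kernel $\hat f(k-k')n(k,k')$ with
\[
|n(k,k')|\le C\la k-k'\ra^5\la k\ra^{-1/2}.
\]
The estimates follow from Young's convolution inequality. The part of the kernel with $|k|\le L$ is Hilbert--Schmidt, and the remaining part has norm $O(L^{-1/2})$. Hence $\mathsf K$ is compact.
\end{proof}

\end{document}
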